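\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{subsection}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\Q}{\mathbb Q}
\newcommand{\bG}{\mathbf G}\newcommand{\cS}{\mathcal S}\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}\newcommand{\cP}{\mathcal P}\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}
\newcommand{\Op}{\operatorname{Op}}\newcommand{\Sk}{\operatorname{Sk}}
\newcommand{\CS}{\operatorname{CS}}\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\tr}{\operatorname{tr}}\newcommand{\ad}{\operatorname{ad}}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}

\begin{document}

\title[Galois symmetry of the Chern--Simons series]{A Galois symmetry for the perturbative Chern--Simons series of closed $3$--manifolds}
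\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach a power series to every nondegenerate complex flat connection on a closed $3$--manifold, for any simple and simply connected gauge group. For a unitary connection it is the series of loop corrections in the large level asymptotics of the Witten--Reshetikhin--Turaev invariants. In general it is obtained from these invariants by analytic continuation.

We prove that the series is a topological invariant and that Galois conjugate connections have Galois conjugate series. Its coefficients are therefore algebraic numbers. For a closed hyperbolic manifold they lie in the invariant trace field, as predicted by Dimofte, Gukov, Lenells and Zagier.
\end{abstract}

\maketitle

\section{Introduction}

This article studies the higher order terms in the contribution of a flat connection to Witten's invariants of a closed $3$--manifold $M$.

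Witten \cite{W} predicted that a flat connection $\rho$ with vanishing adjoint cohomology contributes a term
\[
c_\rho\, e^{2\pi i r\CS(\rho)}\,\Phi_\rho(2\pi i/r),\qquad \Phi_\rho\in 1+\hbar\,\C[[\hbar]], \tag{$*$}
\]
to the quantum invariant $Z_r(M)$ when the shifted level $r$ is large; see \cite[Conjectures 7.6 and 7.7]{O}. The constant $c_\rho$ should come from Reidemeister torsion and spectral flow. It is the subject of the work of Jeffrey \cite{J}, Kirk and Klassen \cite{KK} and Himpel \cite{H} on torus bundles.

Our subject is the series $\Phi_\rho$. Its coefficients are modelled on Feynman integrals over configuration spaces \cite{AS}, which give no hint of an arithmetic structure. Such a structure was nevertheless conjectured by Garoufalidis \cite{Ga} and by Dimofte, Gukov, Lenells and Zagier \cite{DGLZ}. The latter predicted that the complex flat connection of a hyperbolic manifold has a series of this kind, with coefficients in the trace field.

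The closest earlier work concerns cusped manifolds and the group $SL_2(\C)$. Dimofte and Garoufalidis \cite{DG} defined a series from an ideal triangulation, and Garoufalidis, Storzer and Wheeler \cite{GSW} proved its invariance; see \cite{GSWZ} for its finer arithmetic. For closed manifolds a Dehn filling formula was proposed in \cite{GRY}, and one example is analyzed in depth in \cite{Wh}. Asymptotics of $Z_r(M)$ itself have been obtained for Seifert homology spheres \cite{LR,A+}, for surgeries on the figure eight knot \cite{CM} and for classes of mapping tori \cite{AH,AP,C,I}. Where algebraic coefficients appear in these works, they are read off from an explicit formula. We give an argument which needs no such formula for $M$ and applies in every rank.

Our results are organized as follows.
\begin{itemize}
\item Section \ref{s:frames} equips the space of formal Darboux frames of the skein algebra of a surface with a closed algebraic $2$--form (Proposition \ref{p:form}).
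\item In Section \ref{s:amp} we assign a piece of the quantum invariant, called an amplitude, to each real path of frames joining the two sides of a Heegaard splitting. The $2$--form governs the variation of amplitudes to all orders (Theorem \ref{t:var}).
\item Section \ref{s:torus} evaluates one amplitude on a torus bundle over the circle (Proposition \ref{p:torus}).
\item In Section \ref{s:series} we continue the amplitudes analytically. This defines a series $\Phi_{M,\rho}$ for every nondegenerate complex flat connection. The main result is Theorem \ref{t:main}: the series is a topological invariant, it is the series in $(*)$ when $\rho$ is unitary, and
\[
\Phi_{M,\sigma\rho}=\sigma\,\Phi_{M,\rho}\qquad\text{for every }\sigma\in\Aut(\C).
\]
For a closed hyperbolic manifold the coefficients lie in the invariant trace field (Corollary \ref{c:hyp}).
\end{itemize}

The mechanism is the following. Like the Chern--Simons invariant, each coefficient of $\log\Phi_{M,\rho}$ is a relative period of an algebraic $2$--form. The existence of the quantum theory at every integer level forces the forms which belong to the loop corrections to be exact. Their periods thus reduce to values of algebraic functions.

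Several ingredients are borrowed. The frames and their curvature come from Fedosov quantization \cite{Fe,BK}, and for Lagrangian modules from \cite{BGKP}. Handlebodies are treated as such modules in \cite{GJS}, and formal pairings at Lagrangian intersections appear in \cite{KS}. The semiclassical view of curve operators and knot states is that of \cite{MP,CM}.

We do not compute $c_\rho$, and we do not treat reducible or degenerate connections. Nor do we compare $\Phi_{M,\rho}$ with the integrals of \cite{AS} or the series of \cite{GRY}.

\section{Preliminaries}

\subsection{Setup}

The following conventions hold throughout.
\begin{enumerate}
\item $G$ is a compact, simple, simply connected Lie group with center $Z$, maximal torus $T$ and Weyl group $W$. The inner product on $\mathfrak g$ gives the shortest vectors of $\Lambda=\ker(\exp|_{\mathfrak t})$ square length $2$. The complexification $\bG$ carries its split $\Q$--structure, so $\Aut(\C)$ acts on representations in $\bG$.
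\item A representation $\rho$ in $\bG$ is \emph{unitary} if it is conjugate into $G$. It is \emph{good} if it lies in no proper parabolic subgroup and has centralizer $Z$. A good representation of $\pi_1M$ is \emph{nondegenerate} if $H^1(M;\ad\rho)=0$. It is then an isolated point of a variety over $\Q$. So the fixed field $F_\rho$ of
\[
\{\sigma\in\Aut(\C)\mid \sigma\rho\text{ and }\rho\text{ are conjugate in }\bG/Z\}
\]
is a number field.
\item $M=H_-\cup(\Sigma\times[0,1])\cup H_+$ is a closed, connected, oriented $3$--manifold with a Heegaard splitting of genus $g\ge4$. We put
\[
\CS(A)=-\tfrac12\int_M\la A\wedge(dA+\tfrac13[A\wedge A])\ra,\qquad \omega(a,a')=\int_\Sigma\la a\wedge a'\ra .
\]
\item The integer $r$ is the level plus the dual Coxeter number. In a statement about sequences indexed by $r$ we set $\hbar=2\pi i/r$, and a formal series stands for any sequence asymptotic to it. We write $x\equiv y$ if $x-y=O(r^{-J})$ for all $J$. We write $x\doteq y$ if $x\equiv ky$ for a constant $k\ne0$ independent of $r$.
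\end{enumerate}

\subsection{Character varieties}

Let $X(Y)$ be the $\bG$--character scheme of a manifold $Y$, and put $X=X(\Sigma)$ and $L_\pm=X(H_\pm)\subset X$. The good locus $X^\circ$ is smooth and symplectic, of dimension $2n=(2g-2)\dim G$, and $L_\pm$ meet it in Lagrangian submanifolds. A nondegenerate representation of $\pi_1M$ is the same as a transverse intersection point of $L_-$ and $L_+$ in $X^\circ$. The unitary loci are denoted by $\cM\subset X$ and $\cM^\circ\subset X^\circ$.

\begin{lem}\label{l:top}
\begin{enumerate}
\item $\cM^\circ$ and $X^\circ$ are connected and simply connected, and the inclusion induces an isomorphism on $\pi_2$.
\item The good characters of a free group of rank $k\geq3$ form a smooth, irreducible, simply connected variety. Its unitary locus is connected and Zariski dense.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The space $\cM^\circ$ is the moduli space of regularly stable $\bG$--bundles on a Riemann surface, which is connected and simply connected \cite[Section 3]{BMP}. Nonabelian Hodge theory \cite{Si} identifies $X^\circ$ with the manifold of regularly stable Higgs bundles. This contains $T^*\cM^\circ$ as an open subset whose complement has complex codimension at least two \cite[Theorem II.6]{Fa}.

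(2) A tuple which is not good lies in a conjugate of one of finitely many subgroups of positive codimension, namely a parabolic or the centralizer of a noncentral semisimple element. Such tuples have codimension at least $k-1$ in $\bG^k$, and likewise in $G^k$. The connected group $\bG/Z$ acts freely on the others, and $G^k$ is Zariski dense.
\end{proof}

\subsection{Skein modules}

Consider the modules over the Drinfeld--Jimbo quantum group which are free of finite rank over the ring $\C\{\hbar\}$ of convergent series. We choose the parameter so that the twist of highest weight $\mu$ is $e^{\hbar\la\mu,\mu+2\varrho\ra/2}$, where $\varrho$ is the Weyl vector. These modules form a ribbon category which reduces to $\operatorname{Rep}\bG$ modulo $\hbar$. Its $\hbar$--adic completion is defined over $\Q[[\hbar]]$.

Let $\Sk(Y)$ be the module of colored ribbon graphs in a $3$--manifold $Y$ modulo local relations. Modulo $\hbar$ crossings are invisible, so graphs can be pushed into a $1$--skeleton. There the Peter--Weyl theorem identifies them with invariant polynomials in the holonomies, and the $2$--cells impose the relations of $\pi_1Y$. Thus
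\begin{equation}\label{e:symbol}
\Sk(Y)/\hbar=\mathcal O(X(Y)).
\end{equation}
We call the class modulo $\hbar$ the \emph{symbol}.

Stacking makes $\cS=\Sk(\Sigma\times[0,1])$ an algebra. If $A,A'$ have symbols $a,a'$, changing crossings shows that $[A,A']=\hbar\{a,a'\}$ modulo $\hbar^2$. Here $\{\,,\}$ is Goldman's bracket for the form $(2\pi i)^2\omega$ \cite{Go,AMR}, with the convention that $\{p,q\}=1$ for $dp\wedge dq$. We write $\cS_z$ for the completion of $\cS$ at the maximal ideal of a point $z\in X$.

The empty graph generates $\Sk(H_\pm)$ over $\cS$. Its annihilator is a left ideal $I_-$ for $H_-$ and a right ideal $I_+$ for $H_+$. By \eqref{e:symbol} the symbols of $I_\pm$ are exactly the functions vanishing on $L_\pm$.

\subsection{The quantum invariants}

We use the unitary Reshetikhin--Turaev theory \cite{T,BaK,We}, normalized by $Z_r(S^1\times S^2)=1$ and with the usual signature correction. It has the following properties.
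\begin{enumerate}
\item[(Q1)] The surface $\Sigma$ has a finite dimensional Hilbert space $\cH_r$, on which a given element of $\cS$ acts for all large $r$. Its norm is bounded, since a graph can be cut into unitary braids and finitely many cups, caps and coupons. The Hermitian structure exists for a generic quantum parameter \cite[Section 4]{Ki}, \cite{We}. So adjoints are induced by an anti-involution of $\cS$, which conjugates symbols on $\cM$.
\item[(Q2)] There are vectors $v_\pm\in\cH_r$ of polynomially bounded norm with $Z_r(M,A)=\la Av_-,v_+\ra$ for $A\in\cS$. For any operator $B$ put $Z_r[B]=\la Bv_-,v_+\ra$. This vanishes on $I_+B$ and on $BI_-$. The quotient $\la Av_\pm,v_\pm\ra/\|v_\pm\|^2$ converges to the Haar integral of the symbol of $A$ over $\operatorname{Hom}(\pi_1H_\pm,G)$. Indeed, a graph which crosses a meridian disc once, with a nontrivial irreducible color, contributes zero.
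\item[(Q3)] A simple closed curve $\gamma\subset\Sigma$ splits $\cH_r$ into summands labelled by the points $\xi\in r^{-1}\Lambda^*$ of the open alcove. Colored by $V$, the curve acts by $\tr_V\exp\xi$. The operator $\tau=e^{-\pi ir|\xi|^2}$ conjugates graphs by a Dehn twist along $\gamma$. If $H_-$ is changed by $\pm1$ surgery on $\gamma$, then $Z_r[B]$ changes to $\epsilon e^{b\hbar}Z_r[B\tau^{\pm1}]$. The framing corrections $\epsilon$, an eighth root of unity, and $b\in\Q$ depend only on the surgery.
\end{enumerate}

\section{Localizing the quantum invariants}

\subsection{A symbol calculus}

Choose self-adjoint $Y_1,\dots,Y_N\in\cS$ whose symbols generate $\mathcal O(X)$. We enlarge this list whenever convenient. The symbols embed $\cM$ in $\R^N$. For a smooth compactly supported function $f(y)=\int\tilde f(\xi)e^{i\xi\cdot y}d\xi$ put
\[
\Op(f)=\int\tilde f(\xi)\,e^{i\xi\cdot Y}d\xi .
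\]
This is the Weyl functional calculus of \cite{An}. Let $\Psi$ consist of the sequences of operators with an expansion $\sum\hbar^j\Op(f_j)$ in norm, and call $f_0|_\cM$ the symbol. An operator or a vector is \emph{negligible near} $z$ if it is $\equiv0$ after multiplication by $\Op(\chi)$, for some $\chi$ equal to $1$ near $z$.

\begin{prop}\label{p:calc}
\begin{enumerate}
\item $\Psi$ is an algebra which contains the operators of $\cS$. Its product is given by bidifferential operators, and $\Op(f)\equiv0$ if $f$ vanishes near $\cM$.
\item Let $H_t\in\Psi$ be a smooth family with real $f_0$. The solution of $\hbar\dot U_t=-H_tU_t$, $U_0=1$, and its inverse are bounded. Conjugation by $U_t$ preserves $\Psi$ and moves symbols and supports by the Hamiltonian flow.
\item Near $z\in\cM^\circ$ the symbol is determined by the operator, and it vanishes only on $\hbar\Psi$. The map $\cS\to\cS_z$ extends to a surjective homomorphism $\Psi\to\cS_z$, the \emph{jet}, which depends only on the Taylor series of the $f_j$ at $z$.
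\end{enumerate}
\end{prop}

\begin{proof}
(1) Put $E(\xi)=e^{i\xi\cdot Y}$. This is unitary, and $[Y_j,\cS]\subset\hbar\cS$. So for $A\in\cS$ Taylor's formula expands $E(\xi)AE(\xi)^{-1}$ as a series in $\hbar$ which begins with $A$ and whose coefficients are $\cS$--valued polynomials in $\xi$. The error after $J$ terms is $O(r^{-J})$ times a polynomial in $|\xi|$. Apply this to
\[
-i\partial_jE(\xi)=\int_0^1E(s\xi)Y_jE(s\xi)^{-1}ds\;E(\xi),
\]
and then to the $s$--derivative of $E(s\eta)E(\xi+(1-s)\eta)$. We obtain series $B_j$ and $B$ of the same kind with
\[
-i\partial_jE(\xi)\sim(Y_j+\hbar B_j(\xi))E(\xi),\qquad E(\eta)E(\xi)\sim(1+\hbar B(\xi,\eta))E(\xi+\eta).
\]
Every element of $\cS$ is a polynomial in the $Y_j$ modulo $\hbar\cS$. Integrating against Fourier transforms, and using induction on the order in $\hbar$, gives
\begin{equation}\label{e:prod}
A\Op(f)\sim\sum\hbar^j\Op(A_jf),\qquad \Op(f)\Op(f')\sim\sum\hbar^j\Op(C_j(f,f')).
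\end{equation}
The $A_j$ and $C_j$ are differential and bidifferential operators with polynomial coefficients. The operator $A_0$ is multiplication by the symbol of $A$, and $C_0$ is the product. The antisymmetrization of $C_1$ can be taken to be a real bivector extending the Poisson bracket.

The $Y_j$ commute in the $C^*$--algebra of bounded sequences modulo null sequences. If $K$ is their joint spectrum, then $\limsup\|\Op(f)\|=\sup_K|f|$. By \eqref{e:symbol} a point of $K$ is the character of a completely reducible representation $\rho$.

Any loop $\gamma$ in $\Sigma$ is represented by a knot in $\Sigma\times[0,1]$ with one minimum and one maximum. Colored by $V$, this knot acts as a cup, a unitary braid and a cap, so its norm is at most the quantum dimension of $V$. Hence $|\tr_V\rho(\gamma)|\le\dim V$. A completely reducible representation with bounded traces has bounded image. Therefore $K\subset\cM$.

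If $f$ vanishes near $\cM$, choose $f'$ with the same property and equal to $1$ near the support of $f$. Then $\Op(f)\equiv\Op(f')\Op(f)$ and $\|\Op(f')\|\to0$, so $\Op(f)\equiv0$. In the same way $\Op(f)\equiv1$ if $f=1$ near $\cM$. With \eqref{e:prod} this proves (1).

(2) The operator $H_t/\hbar$ is skew-adjoint up to a bounded term, which gives the bounds. The rest is Egorov's theorem. By \eqref{e:prod} the equation $\hbar\dot B=-[H_t,B]$ is solved order by order by transport equations on $\R^N$. Duhamel's formula shows that the solution is $\equiv U_tB_0U_t^{-1}$.

(3) By (Q2) the set $K$ contains $L_-\cap\cM$. By (2) it is invariant under Hamiltonian flows, so it contains $\cM^\circ$. Thus the operator determines the symbol. If $f$ vanishes on $\cM$ near $z$, then locally $f=\sum b_kf_k$ with polynomials $b_k$ in the ideal of $X$. Since $b_k(Y)\in\hbar\cS$, formula \eqref{e:prod} rewrites $\Op(f)$ near $z$ as an element of $\hbar\Psi$.

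For a polynomial $f$, let $\Op(f)\in\cS$ be its symmetrization in the $Y_j$. The derivation of \eqref{e:prod} is valid formally in $\xi$. So \eqref{e:prod} holds for polynomials, and hence for power series at $z$ with values in $\cS_z$. Replacing each $f_j$ by its Taylor series is therefore multiplicative. It sends an operator which is negligible near $z$ to zero, because the rewriting above applies to the operator and its jet alike and can be repeated indefinitely. Surjectivity is Borel's lemma.
\end{proof}

The computation in (1) also applies to functions of only some of the variables. So $\Psi$ contains the smooth functions of commuting self-adjoint elements of $\cS$. By \eqref{e:prod} an element of $\Psi$ whose symbol is nonzero at $z$ can be inverted near $z$.

\subsection{The contribution of a flat connection}

The moduli space of flat $G$--connections on $M$ is $L_-\cap L_+\cap\cM$. Let $C$ be one of its components. Choose a compact oriented surface $F\subset M$ without closed components, and a self-adjoint $A\in\Sk(F\times[0,1])$ whose symbol has disjoint images on $C$ and on the other components. For example, $F$ can be $\Sigma$ minus a disc. Choose $f\in C_c^\infty(\R)$ equal to $1$ near the first image and to $0$ near the second.

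The surface $F$ lies in some Heegaard surface: add tunnels to one side of $F\times[0,1]$ until it is connected and its complement is a handlebody. By (Q2) the numbers $Z_r(M,A^m)$, $m\geq0$, are then the moments of a finitely supported complex measure on $\R$.

\begin{defn}
The \emph{contribution} $Z_r^C(M)$ is the integral of $f$ against this measure.
\end{defn}

\begin{lem}\label{l:contr}
Up to $\equiv$ the contribution is independent of the choices. For every Heegaard splitting $Z^C_r(M)\equiv Z_r[\Op(\chi)]$, where $\chi$ is $1$ near $C$ and $0$ near the other components. Moreover $Z_r(M)\equiv\sum_CZ_r^C(M)$.
\end{lem}

\begin{proof}
At a point of $\cM\setminus L_-$ some element of $I_-$ has nonzero symbol, so $v_-$ is negligible there. The same holds for $v_+$ and $L_+$. Hence $Z_r[B]\equiv0$ if $B\in\Psi$ is negligible near $L_-\cap L_+\cap\cM$. If $F\subset\Sigma$, it follows that $Z_r^C(M)=Z_r[f(A)]\equiv Z_r[\Op(\chi)]$. Two choices of $F$ can be made disjoint by an isotopy and then placed in one Heegaard surface. The last statement follows by adding the cutoff functions.
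\end{proof}

\section{A closed $2$--form on the space of frames}\label{s:frames}

\subsection{Frames}

Let $D=\C[[q_1,\dots,q_n,p_1,\dots,p_n,\hbar]]$ with the Moyal product, so that $[p_i,q_j]=\hbar\delta_{ij}$. Write $Dq=\sum Dq_i$ and $pD=\sum p_iD$.

\begin{lem}\label{l:flat}
For $z\in X^\circ$, the algebra $\cS_z$ and the completions at $z$ of $\Sk(H_\pm)$ have no $\hbar$--torsion.
\end{lem}

\begin{proof}
For a cyclic $\cS$--module $\mathcal N$, let $\mathfrak T(\mathcal N)$ be the ideal of symbols of those $m\in\mathcal N$ for which $\hbar^jm\in\hbar^{j+1}\mathcal N$ for some $j$. Completion is exact by the Artin--Rees property, so it suffices to show that $\mathfrak T(\mathcal N)$ vanishes near $z$.

For a handlebody such an $m$ defines a vector of norm $O(1/r)\|v_\pm\|$, so its symbol is zero by (Q2). Consequently $\mathfrak T(\cS)$ vanishes on $L_-$. It is also closed under brackets with arbitrary functions. Its elements therefore vanish to infinite order at a point of $X^\circ$, and thus on all of $X^\circ$.
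\end{proof}

By the formal Darboux theorem \cite{Fe,BK} it follows that $\cS_z\cong D$.

\begin{lem}\label{l:normal}
Let $I$ be a left ideal and $J$ a right ideal of $D$. Suppose that their quotients have no $\hbar$--torsion, and that they reduce modulo $\hbar$ to $(q_1,\dots,q_m)$ and $(p_1,\dots,p_m)$. Then an inner automorphism carries them to $\sum_{i\le m}Dq_i$ and $\sum_{i\le m}p_iD$. The same holds for either ideal alone.
\end{lem}

\begin{proof}
Every class in $D/I$ has a unique representative free of $q_1,\dots,q_m$. So $I$ is generated by elements $q_i+\hbar^kb_i$ with $k\ge1$ and $b_i$ free of these variables. The commutators of the generators lie in $I$ and are free of these variables, so they vanish. To leading order this says that $b_i=\partial b/\partial p_i$ for some $b$. Conjugation by $\exp(-\hbar^{k-1}b)$ increases $k$, and we iterate. Now treat $J$ in the same way. This uses elements which commute with $q_1,\dots,q_m$, so it preserves $I$.
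\end{proof}

\begin{defn}
A \emph{frame} at $z\in X^\circ$ is a continuous $\C[[\hbar]]$--algebra isomorphism $\kappa\colon\cS_z\to D$. Let $\cF$ be the space of all frames. Let $\cF_-$ consist of the frames for which $\kappa(I_-)$ generates $Dq$, and $\cF_+$ of those for which $\kappa(I_+)$ generates $pD$. A frame is \emph{real} if $z\in\cM^\circ$ and its reduction modulo $\hbar$ is a real formal chart of $\cM^\circ$.
\end{defn}

The space $\cF$ is a principal bundle over $X^\circ$ for $\Aut D$, which is an extension of $Sp(2n,\C)$ by a pro-unipotent group. It is an inverse limit of smooth varieties over $\Q$, all of the same homotopy type \cite{BK}. Every statement about a single coefficient of a series refers to one of these varieties.

By Lemmas \ref{l:flat} and \ref{l:normal}, $\cF_\pm$ is a principal bundle over $L_\pm\cap X^\circ$, also defined over $\Q$. Its group is an extension of $GL(n,\C)$ by a pro-unipotent group. The same is true of $\cF_-\cap\cF_+$ over a transverse intersection point. The real frames form bundles of the same kind, with the corresponding real linear groups.

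Lemma \ref{l:top} shows that $\cF$ is simply connected, that $H_2(\cF)\cong\pi_2(\cM^\circ)$, and that $\cF_\pm$ is connected with fundamental group generated by a loop in a fiber.

\subsection{The $2$--form}

We have $D=\C[[\hbar]]\oplus(pD+Dq)$. Let $\lambda\colon D\to\C[[\hbar]]$ be the projection.

View a path of frames $\kappa_t$ as a path of homomorphisms $\cS\to D$. Every derivation of $D$ has the form $\hbar^{-1}\ad\Theta$. So there is a unique $D$--valued $1$--form $\Theta$ on $\cF$ with
\begin{equation}\label{e:theta}
\hbar\,\dot\kappa_t(A)=[\Theta(\dot\kappa_t),\kappa_t(A)],\qquad\lambda\circ\Theta=0 .
\end{equation}
For a family of frames with parameters $s,t$ write $\Theta_s=\Theta(\partial_s\kappa)$ and $\Theta_t=\Theta(\partial_t\kappa)$. Equality of mixed derivatives shows that
\begin{equation}\label{e:curv}
\Omega(\partial_s,\partial_t):=\partial_s\Theta_t-\partial_t\Theta_s-\hbar^{-1}[\Theta_s,\Theta_t]
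\end{equation}
is central. Applying $\lambda$, we see that it equals $-\hbar^{-1}\lambda[\Theta_s,\Theta_t]$. Write
\[
\Omega=\sum_{j\ge0}\hbar^j\Omega_j,\qquad \Xi=-\sum_{j\ge2}\hbar^{j-1}\Omega_j .
\]

\begin{prop}\label{p:form}
\begin{enumerate}
\item Each $\Omega_j$ is a closed regular $2$--form defined over $\Q$, and $\Omega_0=4\pi^2\omega$.
\item $\Omega$ vanishes on $\cF_-$ and on $\cF_+$.
\item $\Xi$ vanishes on the orbits of $Sp(2n,\C)$. Its integral is zero over any surface in a fiber of $\cF$ with boundary in $\cF_-$, or with boundary in $\cF_+$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The construction is algebraic over $\Q$, and $d\Omega=0$ is the Bianchi identity. If the base point moves with velocity $(\dot q,\dot p)$, then the linear part of $\Theta$ modulo $\hbar$ is $\dot q\cdot p-\dot p\cdot q$. Hence $\Omega_0=-dp\wedge dq=-(2\pi i)^2\omega$.

(2) Along $\cF_-$ we have $[\Theta,Dq]\subset Dq$. So the class of $\Theta$ in $D/Dq=\C[[p,\hbar]]$ is constant in $p$, and it is zero since $\lambda\Theta=0$. Thus $\Theta\in Dq$ and $\lambda[\Theta_s,\Theta_t]=0$. The case of $\cF_+$ is symmetric.

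(3) Along an orbit $\Theta$ is a quadratic form plus a constant. The commutator of two quadratic forms is $\hbar$ times a quadratic form, and $\lambda$ of a quadratic form lies in $\hbar\C$. So $\Omega=\hbar\Omega_1$ there. The pair consisting of a fiber and its part in $\cF_\pm$ is homotopy equivalent to its intersection with one orbit. With (1) and (2) this gives the last claim.
\end{proof}

\section{Amplitudes on a closed $3$--manifold}\label{s:amp}

\subsection{Objective}

Let $\cP$ be the space of piecewise smooth paths in $\cF$ from $\cF_-$ to $\cF_+$. It is connected. We attach two quantities to a real path $c=(\kappa_t)\in\cP$ lying over a path $z_t$ in $\cM^\circ$, and we determine how they vary.

The first is classical. Lift $z_t$ to a path of flat connections on $\Sigma$, regard this as a connection on $\Sigma\times[0,1]$, and extend it by flat connections on $H_\pm$. Let $\CS(c)\in\R/\mathbb Z$ be the Chern--Simons invariant of the result. The first variation of $\CS$ gives, for a homotopy $c_s$,
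\begin{equation}\label{e:cs}
\partial_s\CS(c_s)=\int_0^1\omega(\partial_s,\partial_t)\,dt .
\end{equation}

For the second, choose $H_t\in\Psi$ with real $f_0$ and $\kappa_t(H_t)=\Theta(\dot\kappa_t)$. Here a frame is applied to an operator through its jet. Let $U_t$ be as in Proposition \ref{p:calc}(2). The flow of $H_t$ carries $z_0$ along $z_t$. Equation \eqref{e:theta} holds for $A\in\Psi$, since each coefficient involves only a finite jet. Differentiating in $t$ therefore shows that
\begin{equation}\label{e:transport}
\kappa_t(U_tBU_t^{-1})=\kappa_0(B),\qquad B\in\Psi .
\end{equation}
The \emph{amplitude} of $c$ is
\[
\cA_r(c)=Z_r[\Op(\chi)U_1],
\]
where $\chi$ equals $1$ near $z_1$ and has sufficiently small support. For a constant path at a nondegenerate unitary $\rho$ we may take $H_t=0$. Then $\cA_r(c)\equiv Z_r^\rho(M)$ by Lemma \ref{l:contr}.

\begin{lem}\label{l:insert}
For $B\in\Psi$ we have $Z_r[\Op(\chi)BU_1]\equiv\lambda(\kappa_1B)\,\cA_r(c)$.
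\end{lem}

\begin{proof}
The functional $B\mapsto Z_r[BU_1]$ kills $I_+\Psi$ and $\Psi\,U_1I_-U_1^{-1}$. By \eqref{e:transport} the frame $\kappa_1$ maps these ideals onto $pD$ and $Dq$. So their symbols contain a coordinate system centered at $z_1$.

An element of $\Psi$ supported close to $z_1$ is therefore the sum of a constant multiple of $\Op(\chi)$, elements of the two ideals, and $\hbar$ times another such element. Iterating gives the formula with some series in place of $\lambda(\kappa_1B)$. Applying $\lambda\kappa_1$ to the same decomposition identifies the series.
\end{proof}

In particular the amplitude does not depend on $\chi$. We will see in a moment that it does not depend on $H_t$.

\subsection{A variation formula for amplitudes}

\begin{thm}\label{t:var}
Let $c_s$ be a homotopy in $\cP$ between real paths $c_0$ and $c_1$. Assume that
\begin{enumerate}
\item[(a)] all the $c_s$ are real, or
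\item[(b)] the homotopy changes only an initial or a final segment, within one fiber of $\cF$.
\end{enumerate}
Then
\[
\cA_r(c_1)\doteq e^{2\pi ir(\CS(c_1)-\CS(c_0))}\exp\Big(\iint\Xi(\partial_s,\partial_t)\,ds\,dt\Big)\,\cA_r(c_0).
\]
Any two real paths in $\cP$ are joined by a sequence of such homotopies.
\end{thm}

Case (a) amounts to a differential equation. Case (b) is needed because real paths have a Maslov index, and it rests on a Gaussian integral.

\subsection{Proof of Theorem \ref{t:var}}

In case (a) choose $H_{s,t}$ smoothly in $s$. By Duhamel's formula $\hbar\,\partial_sU_{s,1}=-B_sU_{s,1}$, where
\[
B_s=\int_0^1U_{s,1}U_{s,t}^{-1}\,(\partial_sH_{s,t})\,U_{s,t}U_{s,1}^{-1}\,dt\in\Psi .
\]
Equations \eqref{e:transport}, \eqref{e:theta} and \eqref{e:curv} give
\begin{align*}
\kappa_{s,1}(B_s)=\int_0^1\kappa_{s,t}(\partial_sH_{s,t})\,dt
&=\int_0^1\big(\partial_s\Theta_t-\hbar^{-1}[\Theta_s,\Theta_t]\big)dt\\
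&=\int_0^1\big(\partial_t\Theta_s+\Omega(\partial_s,\partial_t)\big)dt .
\end{align*}
We can keep $\chi$ locally constant in $s$. Since $\lambda\Theta_s=0$, Lemma \ref{l:insert} yields
\[
\partial_s\cA_r(c_s)\equiv-\frac1\hbar\int_0^1\Omega(\partial_s,\partial_t)\,dt\cdot\cA_r(c_s).
\]
The term $-\Omega_0/\hbar=2\pi ir\omega$ is imaginary, so this equation can be integrated with negligible error. That term gives the Chern--Simons factor by \eqref{e:cs}. The term $\Omega_1$ gives a constant, and the remaining terms give $\Xi$. Applied to a fixed path, the same computation shows that $\cA_r(c)$ is independent of $H_t$.

In case (b) consider an initial segment over a point $z$. Up to real homotopy, two such segments differ by an element of the fundamental group $\mathbb Z$ of the real Lagrangian Grassmannian. This group is generated by the \emph{half turn}: the linear flows of $p_1^2/2$, $q_1^2$ and $p_1^2/2$, in this order and each for unit time. By (a) and Proposition \ref{p:form}(3) it suffices to show that prefixing a half turn multiplies the amplitude by a constant. We may do this at one frame of our choice in each component of the real part of $\cF_-$ over $z$.

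Take $A\in I_-$ with a real symbol whose differential is nonzero at $z$, and let $Q=(A+A^*)/2$. Solving transport equations along the Hamiltonian field of this symbol produces an invertible $B\in\Psi$ and a self-adjoint $P\in\Psi$, with symbol vanishing at $z$, such that
\[
BA\equiv QB,\qquad[P,Q]\equiv\hbar\qquad\text{near }z.
\]
Choose a real frame which sends $B^{-1}QB$ and $B^{-1}PB$ to $q_1$ and $p_1$, and in which $L_-=\{q=0\}$. In the proof of Lemma \ref{l:normal} we now have $b_1=0$, so the conjugations there fix $q_1$ and $p_1$. Thus we can take the frame in $\cF_-$. Changing the signs of $q_2$ and $p_2$ reaches the other component.

Let $u=\Op(\chi)Bv_-$, where $\chi$ is $1$ near $z$ and has very small support. Then $Qu$ is negligible near $z$. Put $u_y=e^{yP/\hbar}u$. The spectral theorem gives
\[
e^{\mp P^2/2\hbar}u=k_\pm\int e^{\pm y^2/2\hbar}\,u_y\,dy,\qquad k_\pm^{-1}=\int e^{\pm y^2/2\hbar}dy ,
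\]
and $k_+/k_-$ is a fourth root of unity independent of $r$. Outside a small interval $y\pm P$ is invertible near the support of $\chi$. So, integrating by parts, we may cut off both integrals to small $y$.

For such $y$ we have $(Q+y)u_y\equiv e^{yP/\hbar}Qu$. This is negligible near $z$, because $u$ is supported on $\{q_1=0\}$ and the flow of $P$ changes only $q_1$. The flow of $Q^2$ fixes $z$, so $e^{-Q^2/\hbar}u_y\equiv e^{-y^2/\hbar}u_y$ near $z$. Integrating over $y$, we find that $e^{-Q^2/\hbar}e^{-P^2/2\hbar}u\doteq e^{P^2/2\hbar}u$ near $z$. In other words
\[
e^{-P^2/2\hbar}\,e^{-Q^2/\hbar}\,e^{-P^2/2\hbar}\,u\doteq u\qquad\text{near }z .
\]
After conjugation by $B$, the operator on the left is the one attached to the half turn, up to a constant: its Hamiltonians have quadratic jets, on which $\lambda$ takes values in $\hbar\C$. This proves (b) for initial segments. Final segments are treated by applying the same argument to $v_+$.

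For the last statement, Lemma \ref{l:top} lets us deform two real paths until they lie over the same path in $\cM^\circ$. Up to real homotopy they then differ by segments in the two end fibers. These are removed by homotopies of type (b), since the complex Lagrangian Grassmannian is simply connected. \qed

\subsection{Dehn twists}

Let $\gamma\subset\Sigma$ be a simple closed curve which is trivial or primitive in $\pi_1H_-$. Let $H_-'$ be the result of $\pm1$ surgery on $\gamma$, and mark everything that belongs to the new splitting with a prime. Any two handlebodies with boundary $\Sigma$ are related by such moves. Indeed, the Lickorish twists generate the mapping class group, and each of their curves is trivial or primitive in the standard handlebody.

Let $\mathcal Y\subset\cF_-$ consist of the frames at representations which are trivial on $\gamma$. By Lemma \ref{l:top}(2) it is irreducible, and its real frames are Zariski dense.

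Near $\xi=0$ the function $\frac12(2\pi i)^2|\xi|^2$ is a convergent power series, with rational coefficients, in the differences $\tr_V\exp\xi-\dim V$ for the fundamental representations $V$. Substituting the curve $\gamma$ colored by $V$ for $\tr_V\exp\xi$ defines an element $F_\gamma\in\cS_z$, for each $z$ under $\mathcal Y$. Its symbol vanishes to second order at $z$. The Hessian is a sum of squares of commuting linear functions, the components of the period along $\gamma$. So its linear flow is unipotent, and for $\kappa\in\mathcal Y$ the path
\[
\kappa^\gamma=(\kappa_t),\qquad\kappa_t=\kappa\circ\exp(\pm t\,\hbar^{-1}\ad F_\gamma),
\]
is polynomial in $t$ at each finite order. This family of paths is defined over $\Q$. Let $\ell(\kappa)$ be the series obtained from $b\hbar\mp\hbar^{-1}\lambda(\kappa F_\gamma)$ by deleting the constant term, with $b$ as in (Q3). Note that $\lambda(\kappa F_\gamma)$ is divisible by $\hbar$.

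\begin{prop}\label{p:twist}
For $\kappa\in\mathcal Y$ we have $\kappa_1\in\cF'_-$. Let $\kappa$ be real, let $c$ be a real path from $\kappa_1$ to $\cF_+$, and let $\kappa^\gamma c\in\cP$ be the concatenation. Then
\[
\CS'(c)=\CS(\kappa^\gamma c),\qquad\cA'_r(c)\doteq e^{\ell(\kappa)}\cA_r(\kappa^\gamma c).
\]
\end{prop}

\begin{proof}
Suppose first that $\kappa$ is real, at $z$. Cutting off the power series gives a self-adjoint element of $\Psi$ with jet $F_\gamma$. By (Q3) we have $\tau=e^{-F_\gamma/\hbar}$ on the summands with small $\xi$, and hence near $z$. So $\exp(\pm\hbar^{-1}\ad F_\gamma)$ is the action of the Dehn twist on $\cS_z$, and $\kappa_1\in\cF_-'$. This inclusion extends to all of $\mathcal Y$ by Zariski density.

The Hamiltonian attached to $\kappa^\gamma$ is $\pm(F_\gamma-\lambda(\kappa F_\gamma))$. Thus (Q3) gives the formula for $\cA'_r$. The Chern--Simons invariants agree because the connection can be trivialized near $\gamma$.
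\end{proof}

\section{A contribution on a torus bundle over the circle}\label{s:torus}

The results so far determine amplitudes only up to a common factor depending on $r$. We fix it with a variant of Jeffrey's computation \cite{J}.

\subsection{A nondegenerate connection}

Let $N$ be the boundary of the cyclic plumbing of three disc bundles over $S^2$, with Euler numbers $e\ge3$ and negative edges. It is a torus bundle with hyperbolic monodromy, and it has Heegaard splittings of every genus $g\ge3$. It is a union of three thickened tori. In the $i$--th of them the circle fibers of the plumbing satisfy $e\,a_i=a_{i-1}+a_{i+1}$, with indices modulo $3$. For $w\in W^3$ define a symmetric operator $K_w$ on $\mathfrak t^3$ by
\[
\la\xi,K_w\xi\ra=e\sum|\xi_i|^2-2\sum\la w_i\xi_i,\xi_{i+1}\ra .
\]

Consider a flat connection whose holonomy along $a_i$ is conjugate to $\exp\xi_i$, with $\xi_i$ in the open alcove. On each thickened torus it reduces to $T$. Comparing these reductions gives an element $w\in W^3$, and the relations say that $K_w\xi\in\Lambda^3$. Conversely every solution $(w,\xi)$ comes from a flat connection. Its holonomy around the base normalizes $T$ and represents $w_3w_2w_1$.

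Fix $w$ so that this product is a Coxeter element. The solutions $\xi$ form a lattice of mesh $O(1/e)$. For $w'\ne w$ the condition $(K_w-K_{w'})\xi\in\Lambda^3$ defines a closed, nowhere dense set which is independent of $e$. So for large $e$ there is a solution $\xi^0$, in the product of the open alcoves, which solves the equation for no other $w'$.

A Coxeter element has no eigenvalue $1$ on $\mathfrak t$, so its lifts to $G$ are conjugate under $T$. Its fixed group in $T$ is $Z$. Hence $\xi^0$ belongs to a unique flat connection $\rho_0$, which is good and has finite image.

The fiber has no cohomology with coefficients in $\mathfrak g/\mathfrak t$, since $\xi^0_1$ is regular. On its cohomology with coefficients in $\mathfrak t$ the monodromy has no eigenvalue $1$. By the Wang sequence $\rho_0$ is nondegenerate. Each Galois conjugate $\sigma\rho_0$ is unitary and has all the properties just listed.

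\subsection{Computation of the contribution}

\begin{prop}\label{p:torus}
There is $b_0\in\Q$ such that $Z_r^\rho(N)\doteq e^{2\pi ir\CS(\rho)}e^{b_0\hbar}$ for every Galois conjugate $\rho$ of $\rho_0$.
\end{prop}

\begin{proof}
It suffices to treat $\rho_0$, with a value of $b_0$ that depends only on $N$. Localize with three disjoint annuli, lying in fibers and containing the curves $a_i$. Let $A$ be the sum of the elements $B^*B$, where $B$ is $a_i$ colored by a fundamental representation $V$, minus the constant $\tr_V\exp\xi_i^0$. The symbol of $A$ vanishes at $\rho_0$ and at no other flat $G$--connection.

The plumbing formula and the Kac--Peterson formula for the $S$--matrix \cite{BaK,J} give
\[
Z_r^{\rho_0}(N)\doteq e^{b_0\hbar}\,r^{-3l/2}\sum_{w'\in W^3}\det(w')\sum_{\xi\in(r^{-1}\Lambda^*)^3}\chi(\xi)\,e^{\pi ir\la\xi,K_{w'}\xi\ra}.
\]
Here $l=\dim T$, the number $b_0$ collects the framing corrections, and $\chi$ is a smooth function which equals $1$ near $\xi^0$ and has small support.

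Poisson summation turns the inner sum into a constant times $r^{3l}$ times a sum over $m\in\Lambda^3$ of integrals with phase $\frac12\la\xi,K_{w'}\xi\ra-\la m,\xi\ra$. Only the term with $w'=w$ and $m=K_w\xi^0$ has a stationary point in the support of $\chi$. Since its phase is quadratic and $\chi$ is constant near that point, the integral is $\doteq r^{-3l/2}e^{-\pi ir\la m,K_w^{-1}m\ra}$.

Finally, $\rho_0$ extends over the plumbing as a connection for the normalizer of $T$, with twisted Chern class $m$. The twisted intersection form is $K_w$. By Stokes' theorem $\CS(\rho_0)=-\frac12\la m,K_w^{-1}m\ra$.
\end{proof}

\section{The perturbative series}\label{s:series}

\subsection{Objective}

Call a function $S\colon\cP\to\hbar\,\C[[\hbar]]$ an \emph{action} if every homotopy satisfies
\[
\partial_sS(c_s)=\int_0^1\Xi(\partial_s,\partial_t)\,dt .
\]
An action is holomorphic, and two actions differ by a constant.

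\begin{thm}\label{t:action}
For each Heegaard splitting of genus at least $4$ there is a unique action $S$ such that $\cA_r(c)\doteq e^{2\pi ir\CS(c)}e^{S(c)}$ for all real $c\in\cP$.
\end{thm}

Thus $S$ is the analytic continuation of the loop corrections of the amplitudes. Real paths always exist, even if $M$ has no good unitary connection.

\begin{defn}\label{d:phi}
Let $\rho\colon\pi_1M\to\bG$ be nondegenerate. Choose a frame $\kappa\in\cF_-\cap\cF_+$ at $\rho$, regard it as a constant path, and put $\Phi_{M,\rho}=e^{S(\kappa)}$.
\end{defn}

These frames form a connected set on which every action is constant, so the choice of $\kappa$ is immaterial.

\begin{thm}\label{t:main}
Let $M$ be a closed oriented $3$--manifold and let $\rho\colon\pi_1M\to\bG$ be nondegenerate.
\begin{enumerate}
\item The series $\Phi_{M,\rho}$ of Definition \ref{d:phi} is independent of the Heegaard splitting.
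\item If $\rho$ is unitary, there is a constant $c_\rho\neq0$ such that, to all orders in $1/r$,
\[
Z_r^\rho(M)\sim c_\rho\,e^{2\pi ir\CS(\rho)}\,\Phi_{M,\rho}(2\pi i/r).
\]
\item $\Phi_{M,\sigma\rho}=\sigma\,\Phi_{M,\rho}$ for every $\sigma\in\Aut(\C)$, acting on the coefficients.
\item $\Phi_{M,\rho}\in1+\hbar F_\rho[[\hbar]]$.
\end{enumerate}
\end{thm}

\begin{cor}\label{c:hyp}
Let $M$ be closed and hyperbolic. Let $\rho$ be a lift of the holonomy to $SL_2(\C)$, followed by the principal homomorphism to $\bG$. Then $\rho$ is nondegenerate, and the coefficients of $\Phi_{M,\rho}$ lie in the invariant trace field of $M$.
\end{cor}

\begin{proof}
The holonomy is Zariski dense in $SL_2(\C)$, and the principal $SL_2$ lies in no proper parabolic and has centralizer $Z$. The adjoint representation is a sum of symmetric powers of positive degree, whose first cohomology vanishes \cite{Ra}. The principal homomorphism is defined over $\Q$. An automorphism of $\C$ fixing the invariant trace field preserves the conjugacy class of the holonomy in $PSL_2(\C)$ \cite[Chapter 3]{MR}. So $F_\rho$ is contained in that field.
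\end{proof}

If the holonomy has a unitary Galois conjugate $\rho'$, then by (2) and (3) the series of the hyperbolic structure is determined by the contribution of $\rho'$ to the quantum invariants.

The proofs take three steps. We show that $\Xi$ is exact and use this to build an action from algebraic data over $\Q$. We then show that the correct additive constant is rational, by moving from the torus bundle to $M$ with Dehn twists. Lastly we compare a splitting with its stabilization.

\subsection{An algebraic action}

\begin{prop}\label{p:exact}
The integral of $\Xi$ over every $2$--cycle in $\cF$ vanishes.
\end{prop}

\begin{proof}
The form depends only on $\Sigma$. So we may use a splitting of $N$ and a real frame $\kappa\in\cF_-\cap\cF_+$ at $\rho_0$.

A class in $\pi_2(\cM^\circ)$ lifts to a homotopy of real loops based at $\kappa$, from the constant loop to a loop in the fiber. Contract this loop in the complex fiber, which is simply connected. The result is a sphere in $\cF$, and every class in $H_2(\cF)$ arises in this way.

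The sphere is a homotopy of type (a) followed by one of type (b), and it begins and ends at the constant path. Theorem \ref{t:var} gives $\cA_r(\kappa)\doteq\exp(\int\Xi)\,\cA_r(\kappa)$. By Proposition \ref{p:torus}, $|\cA_r(\kappa)|$ has a nonzero limit. Since $\int\Xi$ has no constant term, it is zero.
\end{proof}

We now use Grothendieck's theorem that algebraic de Rham cohomology over $\Q$, tensored with $\C$, is singular cohomology \cite{Gr}. It shows that each coefficient of $\Xi$ is a coboundary in the \v Cech--de Rham complex over $\Q$. That is, it equals $d\alpha_k$ on the members of an affine cover, where $\alpha_k-\alpha_l=df_{kl}$ and the regular functions $f_{kl}$ form a cocycle. Taken together, these data define a principal bundle on $\cF$ for the additive group $\hbar\,\C[[\hbar]]$, with a connection of curvature $\Xi$, all defined over $\Q$. Locally a section $s$ is parallel if $ds=\alpha_k$.

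Over $\cF_\pm$ the connection is flat by Proposition \ref{p:form}(2). Its monodromy is trivial: the generator of $\pi_1\cF_\pm$ bounds a disc in a fiber, and Proposition \ref{p:form}(3) applies. By \cite{Gr} again, there are regular parallel sections $s_\pm$ over $\cF_\pm$, defined over $\Q$. Let $\Pi_c$ denote parallel transport along $c$. By Stokes' theorem
\[
S^0(c)=\Pi_c\,s_-(c(0))-s_+(c(1))
\]
is an action. On constant paths it is $s_--s_+$, so
\begin{equation}\label{e:galois}
S^0(\sigma\kappa)=\sigma S^0(\kappa)\qquad\text{for }\kappa\in\cF_-\cap\cF_+,\ \sigma\in\Aut(\C).
\end{equation}

\subsection{Proof of Theorem \ref{t:action}}

Uniqueness is clear, since an action has no term of order $\hbar^0$. We prove existence in the stronger form
\begin{equation}\label{e:rational}
S=S^0+u\qquad\text{with }u\in\hbar\,\Q[[\hbar]] .
\end{equation}
Fix $\Sigma$, $H_+$, the bundle and $s_+$, and let $H_-$ vary. By Theorem \ref{t:var} there is, for each $H_-$, a sequence $C_r$ such that
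\[
\cA_r(c)\doteq C_r\,e^{2\pi ir\CS(c)}e^{S^0(c)}\qquad\text{for all real }c .
\]
We must show that $C_r\doteq e^u$ with $u\in\hbar\,\Q[[\hbar]]$.

Suppose first that $M=N$, and let $\kappa\in\cF_-\cap\cF_+$ be a real frame at $\rho_0$. Proposition \ref{p:torus} gives $C_r\doteq e^u$ with $u=b_0\hbar-S^0(\kappa)$. Applied to $\sigma\rho_0$ it also gives $u=b_0\hbar-S^0(\sigma\kappa)$, because $\sigma\kappa$ is a frame in $\cF_-\cap\cF_+$ at that point. By \eqref{e:galois} we get $\sigma u=u$ for all $\sigma$. So $u$ is rational.

Suppose next that the claim holds for $H_-$, and let $H'_-$ be as in Proposition \ref{p:twist}. For $\kappa\in\mathcal Y$ put
\[
E(\kappa)=\ell(\kappa)+\Pi_{\kappa^\gamma}\,s_-(\kappa)-s'_-(\kappa_1).
\]
Parallel transport along a polynomial path is computed by integrating polynomials. Hence the coefficients of $E$ are regular functions on $\mathcal Y$, defined over $\Q$. For real $\kappa$, Proposition \ref{p:twist} says that $C'_r\doteq e^{E(\kappa)}C_r$. So $E$ is constant on the real frames, and by Zariski density on all of $\mathcal Y$. A constant function defined over $\Q$ has a rational value. Thus the claim holds for $H_-'$, and by induction for every handlebody. \qed

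\medskip
With Proposition \ref{p:twist} the theorem gives, for real $\kappa\in\mathcal Y$ and real $c$,
\begin{equation}\label{e:twistS}
S'(c)=S(\kappa^\gamma c)+\ell(\kappa).
\end{equation}

\subsection{Stabilization}

\begin{prop}\label{p:stab}
Stabilizing the Heegaard splitting does not change $\Phi_{M,\rho}$.
\end{prop}

\begin{proof}
Stabilize within a disc of $\Sigma$, and mark the new objects with a tilde. Then $\tilde H_\pm=H_\pm\cup C_\pm$, where $C_\pm$ are compression bodies between $\Sigma$ and $\tilde\Sigma$ whose union along $\tilde\Sigma$ is $\Sigma\times[0,1]$. Let $J_\pm\subset\tilde\cS$ be the annihilator of the empty graph in $C_\pm$.

Along $X^\circ$ the subvarieties $X(C_\pm)\subset\tilde X$ are smooth and coisotropic, and they intersect transversally in the symplectic submanifold $X^\circ$. So at each point of $X^\circ$ there are formal Darboux coordinates $(q,p,\tilde q,\tilde p)$ in which $X(C_-)=\{\tilde q=0\}$ and $X(C_+)=\{\tilde p=0\}$.

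The completions of $\Sk(C_\pm)$ at such a point have no $\hbar$--torsion. To see this for $C_-$, use the notation of Lemma \ref{l:flat}. The ideal $\mathfrak T(\Sk(C_-))$ is closed under brackets with functions vanishing on $X(C_-)$, hence under $\partial/\partial\tilde p$. Gluing on $C_+$ shows that its elements vanish on $X^\circ=\{\tilde p=0\}$. So they vanish in the completion. The case of $C_+$ is symmetric.

Let $\cG$ consist of the frames $\tilde\kappa$ at points of $X^\circ$ for which $J_-$ and $J_+$ generate $\tilde D\tilde q$ and $\tilde p\tilde D$. By Lemma \ref{l:normal} such frames exist at each point. Let
\[
\nu\colon\tilde D\to\tilde D/(\tilde p\tilde D+\tilde D\tilde q)=D
\]
be the projection, so that $\tilde\lambda=\lambda\nu$. The normalizers of the two ideals are $D+\tilde D\tilde q$ and $D+\tilde p\tilde D$, and $\nu$ is a homomorphism on each.

A graph $A$ over the complement of the disc slides through $C_\pm$, so it normalizes $J_\pm$. If a combination of such graphs is zero in $\cS$, then it lies in $J_-$. Hence $A\mapsto\nu\tilde\kappa(A)$ is a homomorphism $\cS\to D$. Modulo $\hbar$ it is a formal chart, so it is a frame $\pi(\tilde\kappa)$.

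The map $\pi\colon\cG\to\cF$ is a fibration. Its fibers are connected, being extensions of $GL(\dim G,\C)$ by pro-unipotent groups. The annihilator for $\tilde H_\pm$ contains $J_\pm$ and the lifts of $I_\pm$, so $\pi^{-1}(\cF_\pm)\subset\tilde\cF_\pm$. Along $\cG$ the form $\tilde\Theta$ normalizes both ideals, and \eqref{e:theta} shows that $\nu\tilde\Theta=\pi^*\Theta$. Therefore $\tilde\Omega=\pi^*\Omega$ on $\cG$.

The space of paths $\tilde c$ in $\cG$ from $\pi^{-1}(\cF_-)$ to $\pi^{-1}(\cF_+)$ is connected. It follows that
\[
\delta=\tilde S(\tilde c)-S(\pi\tilde c)
\]
is a constant which depends only on the splitting. Taking constant paths, we see that it suffices to prove $\delta=0$.

Change $H_-$ by a surgery as in Proposition \ref{p:twist}, with $\gamma$ off the disc. The flow of $F_\gamma$ preserves $\cG$ and commutes with $\pi$, and $\tilde\ell=\ell\circ\pi$. By \eqref{e:twistS}, $\delta$ is unchanged. So we may assume that $M=N$, and take for $\tilde c$ a real constant path at $\rho_0$. Then $\tilde S(\tilde c)=b_0\hbar=S(\pi\tilde c)$ by Lemma \ref{l:contr} and Proposition \ref{p:torus}.
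\end{proof}

\subsection{Proof of Theorem \ref{t:main}}

The operators used in the amplitudes are, for each $r$, polynomials in graph operators. So the amplitudes, and with them $S$, are natural under orientation preserving diffeomorphisms of Heegaard splittings. Now (1) follows from Proposition \ref{p:stab} and the Reidemeister--Singer theorem.

Part (2) is Theorem \ref{t:action} for a real constant path, combined with Lemma \ref{l:contr}. Part (3) follows from \eqref{e:galois} and \eqref{e:rational}.

For (4), let $\epsilon\in H^1(M;Z)$. The central characters of the colors turn a graph into a cycle which pairs with $\epsilon$. Multiplying each graph by this pairing is an automorphism of $\cS$ which preserves $I_\pm$ and induces $\rho\mapsto\epsilon\rho$. It acts on $\cF$, preserving $\Xi$ and $\cF_\pm$. Hence $S\circ\epsilon-S$ is constant, and the constant is zero because $\epsilon$ has finite order. Thus $\Phi_{M,\epsilon\rho}=\Phi_{M,\rho}$.

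If $\sigma\rho$ and $\rho$ are conjugate in $\bG/Z$, then $\sigma\rho$ is conjugate to some $\epsilon\rho$. By (3) such a $\sigma$ fixes $\Phi_{M,\rho}$. So the coefficients lie in $F_\rho$. \qed

\end{document}
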